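\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{\bar\alpha}
\newcommand{\bb}{\bar\beta}

\begin{document}

\title[The Lichnerowicz, Obata and Myers theorems with torsion]{On the Lichnerowicz, Obata and Myers theorems for pseudohermitian manifolds with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The CR version of the Lichnerowicz eigenvalue estimate goes back to Greenleaf in 1985. In dimension three it has been known only under extra hypotheses, such as nonnegativity of the CR Paneitz operator. In this article we prove the sharp three-dimensional estimate, and the rigidity of its equality case, with no extra hypothesis. We also show that Greenleaf's curvature condition implies a Myers theorem in every dimension, without any bound on the torsion or its derivatives. The proofs rest on completing a square in the Bochner formula, which adds a drift along the Reeb field to the sub-Laplacian, and on a refined Kato inequality.
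\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A positive lower bound for the Ricci curvature has three classical consequences. By Myers' theorem the manifold, if complete, is compact with bounded diameter. By Lichnerowicz's theorem its first eigenvalue is at least that of the comparison sphere. By Obata's theorem only the sphere attains this value.

In CR geometry the Levi-Civita connection is replaced by the Tanaka-Webster connection, which has torsion. Let $(M^{2n+1},\theta)$ be a connected, strictly pseudoconvex pseudohermitian manifold without boundary, with Webster Ricci tensor $R_{\alpha\bb}$ and torsion $A_{\alpha\beta}$. Greenleaf \cite{Greenleaf} found that the appropriate substitute for a Ricci lower bound is
\begin{equation}\label{eq:condition}
 R_{\alpha\bb}X^\alpha\overline{X^\beta}-(n+1)\,\bigl|A_{\alpha\beta}X^\alpha X^\beta\bigr|\ \ge\ \kappa|X|^2
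 \qquad\text{for all } X\in T^{1,0}M,
\end{equation}
where $\kappa>0$ is a constant. This is often written as $\Ric-\frac{n+1}{2}\operatorname{Tor}\ge\kappa$; the two forms agree because $X$ may be multiplied by a unit complex number. For compact $M$ and $n\ge3$, he proved that the first positive eigenvalue of the sub-Laplacian satisfies $\lambda_1\ge n\kappa/(n+1)$. Li and Luk \cite{LiLuk} extended this to $n=2$. Chang and Chiu \cite{ChangChiu} proposed the corresponding Obata theorem, and Li and Wang \cite{LiWang} proved it for $n\ge2$.

In dimension three, condition \eqref{eq:condition} reads $R-2|A_{11}|\ge\kappa$, where $R$ is the Webster scalar curvature. Here the argument breaks down, because the Bochner formula contains the Reeb derivative of the eigenfunction with the wrong sign. Li and Luk \cite{LiLuk} treated this case under a condition on derivatives of the torsion. Chiu \cite{Chiu} obtained $\lambda_1\ge\kappa/2$ when the CR Paneitz operator is nonnegative. The rigidity theorems of Li-Wang \cite{LiWang} and Ivanov-Vassilev \cite{IV} also rely on a sign condition for that operator.

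Nonnegativity of the Paneitz operator is automatic for $n\ge2$ by the work of Graham and Lee \cite{GrahamLee}, but it is a serious restriction for $n=1$. Indeed, by Chanillo-Chiu-Yang \cite{CCY} and Takeuchi \cite{Takeuchi}, when $R>0$ it is equivalent to the embeddability of $M$ in some $\mathbb C^N$. It fails for the Rossi spheres, which come arbitrarily close to the standard sphere. Thus these works leave the following question open (see the discussions in \cite{LiWang, IVsurvey}):

\begin{question}\label{q1}
Does Greenleaf's estimate hold in dimension three under condition \eqref{eq:condition} alone?
\end{question}

Our first result answers this question and determines the case of equality.

\begin{theorem}\label{thm:eigen}
Let $(M^3,\theta)$ be a compact pseudohermitian three-manifold with $R-2|A_{11}|\ge\kappa>0$. Then
\[
 \lambda_1\ge\frac\kappa2 .
\]
Equality holds if and only if $(M,\theta)$ is the standard CR sphere $S^3$, with the constant multiple of its standard contact form for which $R=\kappa$.
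\end{theorem}

The situation for Myers' theorem has been less complete, in all dimensions. Sub-Riemannian versions of it were proved by Rumin \cite{Rumin} and Hughen \cite{Hughen} in dimension three, by Baudoin and Garofalo \cite{BG} for Sasakian manifolds, and by Baudoin-Wang \cite{BW} and Agrachev-Barilari-Rizzi \cite{ABR} for contact manifolds. To our knowledge, each of the known versions assumes that the torsion vanishes, or involves derivatives of the torsion, or involves curvature components other than the Ricci tensor. Our second result is that \eqref{eq:condition} suffices. Distances and completeness refer to the Carnot-Carath\'eodory distance $d$.

\begin{theorem}\label{thm:myers}
Let $(M^{2n+1},\theta)$, $n\ge1$, be a complete pseudohermitian manifold satisfying \eqref{eq:condition} with $\kappa>0$. Then $M$ is compact, $\pi_1(M)$ is finite, and $\diam M\le C_n/\sqrt\kappa$, where
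\[
 C_1=56\pi,\qquad C_n=2\pi(n+1)\sqrt{\frac{2(n+2)}{n(4n-1)}}\quad (n\ge2).
\]
\end{theorem}

The sphere with $R_{\alpha\bb}=\kappa\delta_{\alpha\beta}$ has diameter at least $\pi\sqrt{2(n+1)/\kappa}$, so $C_n$ is asymptotically sharp as $n\to\infty$. We make no claim of sharpness for fixed $n$. On the other hand, the coefficient $n+1$ of the torsion in \eqref{eq:condition} cannot be lowered in either theorem, as an example at the end of the article shows.

Combined with Perelman's elliptization theorem (see \cite{MorganTian}), Theorem \ref{thm:myers} gives a classification: {\em a closed three-manifold carries a pseudohermitian structure with $R>2|A_{11}|$ if and only if it is diffeomorphic to a spherical space form.} For the converse direction, recall that every such space form is diffeomorphic to $S^3/\Gamma$ with $\Gamma\subset U(2)$. Topological obstructions to conditions of this type were studied earlier by Cao, Chang and Chen \cite{CCC}.

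For any $o,o'\in M$ we have $d(o,o')\le d(o,x)+d(o',x)$, and we may average this over $x$ if the volume is finite. A complete manifold of finite diameter is compact, and the hypotheses of Theorem \ref{thm:myers} pass to the universal cover. Theorem \ref{thm:myers} therefore reduces to the following statement:

\begin{theorem}\label{thm:mean}
Under the hypotheses of Theorem \ref{thm:myers}, $M$ has finite volume, and for every $o\in M$,
\[
 \frac1{\Vol M}\int_M d(o,\cdot)\le\frac{C_n}{2\sqrt\kappa}.
\]
\end{theorem}

Our strategy comes from the work of Wang, Yau and Zheng \cite{WYZ} on Hermitian surfaces. They do not estimate the torsion error in their Weitzenb\"ock formula. Instead they integrate its divergence part and merge the error into a perfect square. A free parameter is fixed by two opposite restrictions, and a refined Kato inequality pays for the square.

Here the error is the square of the Reeb derivative $u_0$, and we merge it into $(\Delta_bu+su_0)^2$. The cross term is a divergence plus an undifferentiated torsion term, and exactly one value of $s^2$ works, namely $s^2=3$. The resulting operator is not self-adjoint, and a duality argument brings us back to $\lambda_1$. For Theorem \ref{thm:mean}, a refined Kato inequality lets us complete a second square. This yields a nonlinear inequality for positive functions, which we apply to ground states whose potential is a multiple of the distance.

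\section{Preliminaries}

Our conventions for the Tanaka-Webster connection are those of Lee \cite{Lee}, except for the sign of the sub-Laplacian. Let $H=\ker\theta$, with the metric $d\theta(\cdot,J\cdot)$, and let $T$ be the Reeb field. We use local unitary frames $Z_\alpha$ of $T^{1,0}M$, so that $d\theta=i\,\theta^\alpha\wedge\theta^{\ba}$. Repeated indices are summed. Subscripts on a function denote covariant derivatives, taken from left to right, and the index $0$ refers to $T$. All integrals are taken with respect to $\theta\wedge(d\theta)^n$, and $\|\cdot\|$ is the $L^2$ norm.

For a real function $u$, we write $\nabla u$ for the horizontal gradient and put
\[
 |\nabla u|^2=2u_\alpha u_{\ba},\qquad
 \Delta_bu=\dv\nabla u=u_{\alpha\ba}+u_{\ba\alpha},\qquad
 E(u)=\int_M|\nabla u|^2 .
\]
On a compact manifold, $\lambda_1$ is the first positive eigenvalue of $-\Delta_b$. The unit sphere with $\theta=i\bar\partial|z|^2$ has $A=0$, $R_{\alpha\bb}=(n+1)\delta_{\alpha\beta}$ and $\lambda_1=n$. Its first eigenfunctions are the real linear functions, and its horizontal metric is twice the round one.

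We need the following commutation relations from \cite[\S2]{Lee}, the last two in contracted form:
\begin{gather}
 u_{\alpha\beta}=u_{\beta\alpha},\qquad
 u_{\alpha\bb}-u_{\bb\alpha}=i\delta_{\alpha\beta}u_0,\qquad
 u_{0\alpha}-u_{\alpha0}=A_{\alpha\beta}u_{\bb},\label{eq:comm1}\\
 u_{\alpha\beta\bb}=u_{\beta\bb\alpha}+iu_{\alpha0}+R_{\alpha\bb}u_\beta,\label{eq:comm2}\\
 u_{\alpha\bb\ba}=u_{\alpha\ba\bb}-i(n-1)A_{\ba\bb}u_\alpha.\label{eq:comm3}
\end{gather}
Set
\[
 \sigma=u_{\alpha\ba}=\tfrac12(\Delta_bu+inu_0),\qquad
 B_{\alpha\bb}=u_{\alpha\bb}-\frac\sigma n\delta_{\alpha\beta},\qquad
 a=A_{\alpha\beta}u_{\ba}u_{\bb},
\]
and $\Ric(u)=R_{\alpha\bb}u_{\ba}u_\beta$. By \eqref{eq:comm1}, $B$ is Hermitian and trace-free. Condition \eqref{eq:condition} gives
\begin{equation}\label{eq:condition-u}
 \Ric(u)-(n+1)|a|\ge\frac\kappa2|\nabla u|^2 .
\end{equation}

The next identities are known (compare \cite{Greenleaf, GrahamLee, LiWang}). Since everything depends on their coefficients, we include the derivation. The expression $|u_{\alpha\beta}|^2$ is summed over both indices.

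\begin{lemma}\label{lem:identities}
For every real $u\in C_c^\infty(M)$,
\begin{align}
 \int_M\Bigl(|u_{\alpha\beta}|^2+\Ric(u)-\Re(ia)\Bigr)
 &=\frac14\int_M\Bigl((\Delta_bu)^2+n(n+2)u_0^2\Bigr),\label{eq:I}\\
 \int_Mu_0\,\Delta_bu&=-2\int_M\Re a,\label{eq:II}\\
 \int_M|B|^2&=(n-1)\int_M\Bigl(\frac{(\Delta_bu)^2-n^2u_0^2}{4n}-\Re(ia)\Bigr).\label{eq:III}
\end{align}
\end{lemma}

\begin{proof}
Integrating by parts and using \eqref{eq:comm2} and \eqref{eq:comm1}, we get
\begin{align*}
 \int_M|u_{\alpha\beta}|^2
 &=-\int_M\bigl(\sigma_\alpha+iu_{0\alpha}-iA_{\alpha\beta}u_{\bb}+R_{\alpha\bb}u_\beta\bigr)u_{\ba}\\
 &=\int_M\bigl(|\sigma|^2+iu_0\bar\sigma+ia-\Ric(u)\bigr).
\end{align*}
Since $iu_0\bar\sigma=\frac n2u_0^2+\frac i2u_0\Delta_bu$, the real part is \eqref{eq:I} and the imaginary part is \eqref{eq:II}. In the same way, \eqref{eq:comm1} and \eqref{eq:comm3} give
\[
 \int_M|u_{\alpha\bb}|^2
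 =\int_M\bigl(u_{\alpha\bb}u_{\beta\ba}-iu_0\sigma\bigr)
 =\int_M\bigl(\sigma^2+i(n-1)\bar a-iu_0\sigma\bigr).
\]
Taking the real part and subtracting $\frac1n\int_M|\sigma|^2$ gives \eqref{eq:III}.
\end{proof}

The distribution $H$ is bracket generating, so the following classical facts apply. By Chow's theorem, any two points are joined by a horizontal curve. Operators of the form $\Delta_b+sT-W$, with $s\in\mathbb R$ and $W$ smooth, are hypoelliptic, and a set of functions on which $\|u\|^2+E(u)$ is bounded is precompact in $L^2_{\rm loc}$ (H\"ormander \cite{Hormander}). If $W\ge0$, then a smooth function $u\ge0$ with $(\Delta_b+sT-W)u\le0$ is either positive or identically zero (Bony \cite{Bony}).

\section{The Bochner formula with a Reeb drift}\label{sec:drift}

When $n\ge2$, identity \eqref{eq:III} can be used to eliminate $u_0^2$ from \eqref{eq:I}. When $n=1$ it reads $0=0$. The integral on its right side, without the factor $n-1$, is then a multiple of the quadratic form of the Paneitz operator, and it has no sign in general.

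We use \eqref{eq:II} instead. For $n=1$ and any $s\in\mathbb R$, identities \eqref{eq:I} and \eqref{eq:II} give
\begin{equation}\label{eq:general-s}
 \frac14\int_M(\Delta_bu+su_0)^2
 =\int_M\Bigl(|u_{11}|^2+R|u_1|^2-\Re\bigl((s+i)a\bigr)+\frac{s^2-3}{4}\,u_0^2\Bigr).
\end{equation}
The last term is nonnegative if $s^2\ge3$. The torsion term is controlled by \eqref{eq:condition-u} if $|s+i|\le2$, that is, if $s^2\le3$. We therefore take $s=\sqrt3$.

To treat all dimensions together, put
\[
 c=\begin{cases}1-i\sqrt3,&n=1,\\ 1,&n\ge2,\end{cases}
 \qquad
 V_u=c\,u_\alpha Z_{\ba}+\bar c\,u_{\ba}Z_\alpha,
 \qquad
 \cL u=\dv V_u=2\Re(c\,\sigma).
\]
Thus $\cL=\Delta_b+\sqrt3\,T$ for $n=1$, and $\cL=\Delta_b$ for $n\ge2$. In dimension three, $V_u$ is twice the horizontal gradient, rotated through sixty degrees. In all cases
\begin{equation}\label{eq:V}
 \langle V_u,\nabla u\rangle=|\nabla u|^2,\qquad |V_u|=|c|\,|\nabla u| .
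\end{equation}
The formal adjoint $\cL^*$ is obtained by replacing $c$ with $\bar c$, and \eqref{eq:V} holds for it as well. Finally, set $\lambda_*=n\kappa/(n+1)$ and
\[
 S(u)=\begin{cases}4|u_{11}|^2,&n=1,\\[3pt]
 \dfrac{2n}{n+1}\Bigl(|u_{\alpha\beta}|^2+\dfrac{n+2}{n-1}|B|^2\Bigr),&n\ge2.\end{cases}
\]

\begin{proposition}\label{prop:bochner}
If \eqref{eq:condition} holds, then every real $u\in C_c^\infty(M)$ satisfies
\begin{equation}\label{eq:bochner}
 \int_MS(u)+|c|^2\lambda_*E(u)\le\|\cL u\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $n=1$ we have $|c|^2\lambda_*=2\kappa$, and the claim follows from \eqref{eq:general-s} with $s=\sqrt3$ and \eqref{eq:condition-u}. For $n\ge2$ the inequality is the one underlying \cite{Greenleaf, LiLuk, LiWang}. Adding $\frac{n+2}{n-1}$ times \eqref{eq:III} to \eqref{eq:I} gives
\[
 \int_M\Bigl(|u_{\alpha\beta}|^2+\frac{n+2}{n-1}|B|^2+\Ric(u)+(n+1)\Re(ia)\Bigr)
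 =\frac{n+1}{2n}\int_M(\Delta_bu)^2 ,
\]
and we apply \eqref{eq:condition-u} again.
\end{proof}

\section{The first eigenvalue in dimension three}\label{sec:eigen}

In this section $M^3$ is compact with $R-2|A_{11}|\ge\kappa>0$, and $f$ is a nonzero real function with $-\Delta_bf=\lambda f$, where $\lambda=\lambda_1$. Applying \eqref{eq:bochner} to $f$ would be of no use, since $\cL f$ contains the uncontrolled derivative $f_0$. We apply it to a solution of $-\cL u=f$.

\subsection{The estimate}

Consider the completion, in the norm $E^{1/2}$, of the smooth real functions of mean zero. By \eqref{eq:V}, the bilinear form $\int_M\langle V_u,\nabla v\rangle$ is bounded and coercive on this space. Since $\lambda_1>0$ and $\int_Mf=0$, the Lax-Milgram theorem gives a weak solution of
\[
 -\cL u=f,
\]
and $u$ is smooth by hypoellipticity. Proposition \ref{prop:bochner} says that
\begin{equation}\label{eq:upper}
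 4\int_M|u_{11}|^2+2\kappa E(u)\le\|f\|^2 .
\end{equation}
On the other hand, \eqref{eq:V} and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:lower}
 \|f\|^2=\int_M\langle V_u,\nabla f\rangle\le2E(u)^{1/2}E(f)^{1/2}=2\sqrt{\lambda E(u)}\;\|f\| .
\end{equation}
Hence $2\kappa E(u)\le\|f\|^2\le4\lambda E(u)$. In particular $E(u)>0$, and $\lambda\ge\kappa/2$.

\subsection{The case of equality}

The sphere attains equality. Conversely, suppose that $\lambda=\kappa/2$. We will arrive at the overdetermined system studied in \cite{LiWang, IV}. In our situation $f$ comes with a globally defined conjugate function, which permits a short direct argument.

Equality in \eqref{eq:upper} and \eqref{eq:lower} forces $u_{11}=0$ and $V_u=\lambda^{-1}\nabla f$. Thus $f_1=\lambda(1-i\sqrt3)u_1$. The real function $g=(f-4\lambda u)/\sqrt3$ then has $g_1=-\lambda(\sqrt3+i)u_1$, so that
\begin{equation}\label{eq:system}
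 f_{11}=0,\qquad f_{1\bar1}=\tfrac12(-\lambda f+if_0),\qquad g_1=-if_1 .
\end{equation}
The imaginary part of $g_{1\bar1}=-if_{1\bar1}$ gives $g_0=\lambda f$. Applying the last relation in \eqref{eq:comm1}, first to $g$ and then to $f$, we find
\[
 f_{10}=i\lambda f_1+A_{11}f_{\bar1},\qquad f_{01}=i\lambda f_1+2A_{11}f_{\bar1}.
\]
By \eqref{eq:comm2},
\[
 0=f_{11\bar1}=\tfrac12(-\lambda f_1+if_{01})+if_{10}+Rf_1=(R-2\lambda)f_1+2iA_{11}f_{\bar1}.
\]
With $\psi=R-\kappa$, these equations become
\begin{equation}\label{eq:psi}
 A_{11}f_{\bar1}=\frac i2\psi f_1,\qquad
 f_{10}=i\Bigl(\lambda+\frac\psi2\Bigr)f_1,\qquad
 f_{01}=i(\lambda+\psi)f_1=-(\lambda+\psi)g_1 .
\end{equation}

We first show that $\psi$ is constant along the flow of $\nabla f$. Put $N=4|f_1|^2+\lambda f^2$. By \eqref{eq:system} and \eqref{eq:psi},
\[
 N_1=-2if_0f_1=2f_0g_1,\qquad N_0=2\lambda ff_0=2f_0g_0 .
\]
So $dN=2f_0\,dg$, and hence $df_0\wedge dg=0$. On the open set $\{f_1\ne0\}$ we have $g_1\neq0$, so \eqref{eq:psi} gives $df_0=-(\lambda+\psi)\,dg$ there. Differentiating once more gives $d\psi\wedge dg=0$ on this set. Since $dg(\nabla f)=2\Re(g_1f_{\bar1})=0$, we obtain $d\psi(\nabla f)=0$. The same equation holds trivially where $f_1=0$.

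Next we show that $\psi(p)=0$ whenever $f_1(p)=0$. By \eqref{eq:system} and \eqref{eq:psi}, the triple $(f,f_0,\nabla f)$ satisfies a homogeneous linear system of ordinary differential equations along every horizontal curve. By Chow's theorem it vanishes nowhere, since $f\not\equiv0$. Hence $f_{1\bar1}(p)\ne0$. Now differentiate the first equation in \eqref{eq:psi} in the direction $Z_{\bar1}$. As $f_{\bar1\bar1}=0$, at $p$ we get $\psi f_{1\bar1}=0$, so $\psi(p)=0$.

Since $M$ is compact, every trajectory of $\nabla f$ accumulates at a zero of $\nabla f$. Therefore $\psi\equiv0$ and $A_{11}f_{\bar1}\equiv0$. The set $\{f_1=0\}$ has empty interior, because $f_{1\bar1}\ne0$ on it. Thus $A\equiv0$ and $R\equiv\kappa$.

Rescale $\theta$ so that $\kappa=2$ and $\lambda=1$. By Tanno's classification of Sasakian space forms \cite{Tanno}, $M=S^3/\Gamma$ for a subgroup $\Gamma\subset U(2)$ acting freely. The lift of $f$ is a nonzero $\Gamma$-invariant linear function. So $\Gamma$ fixes a point of $S^3$ and must be trivial. This proves Theorem \ref{thm:eigen}.

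\section{Compactness and the diameter bound}\label{sec:myers}

Throughout this section $(M^{2n+1},\theta)$ is complete and satisfies \eqref{eq:condition}, and all functions are real. We prove Theorem \ref{thm:mean} in two stages. First we turn \eqref{eq:bochner} into a nonlinear inequality for positive functions. Then we apply that inequality to a family of ground states.

Fix $o\in M$ and $\varepsilon>0$. The function $d(o,\cdot)$ is continuous and proper, and its distributional horizontal gradient has norm at most one \cite{GN}. Mollifying it in charts, using Friedrichs' lemma and a partition of unity, we obtain a smooth function $\rho$ with
\begin{equation}\label{eq:rho}
 |\nabla\rho|\le1,\qquad \frac{d(o,\cdot)}{1+\varepsilon}\le\rho\le d(o,\cdot)+2\varepsilon .
\end{equation}
We use cutoff functions $0\le\chi_j\le1$, which equal one on $\{\rho\le j\}$, vanish on $\{\rho\ge2j\}$, and satisfy $|\nabla\chi_j|\le2/j$.

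\subsection{The refined Kato inequality and the second square}

We have no control on second derivatives of $\chi_j$. So we extend \eqref{eq:bochner} beyond compactly supported functions by the usual argument for essential self-adjointness.

\begin{lemma}\label{lem:core}
If $u$ is smooth and $u,\cL u\in L^2$, then $E(u)=-\int_Mu\,\cL u<\infty$, and $u$ satisfies \eqref{eq:bochner}.
\end{lemma}

\begin{proof}
Suppose that $v\in L^2$ and $(1-\cL)v=0$ or $(1-\cL^*)v=0$. Then $v$ is smooth. Multiplying by $\chi_j^2v$ and using \eqref{eq:V}, we get
\[
 \int_M\chi_j^2v^2\le\int_M\bigl(2|c|\chi_j|v||\nabla v||\nabla\chi_j|-\chi_j^2|\nabla v|^2\bigr)\le|c|^2\int_Mv^2|\nabla\chi_j|^2 .
\]
Hence $v=0$. In particular, $(1-\cL)C_c^\infty$ is dense in $L^2$.

Choose $u_k\in C_c^\infty$ with $(1-\cL)u_k\to(1-\cL)u$ in $L^2$. Since $\int_Mv(1-\cL)v=\|v\|^2+E(v)$ for $v\in C_c^\infty$, both $u_k$ and $\nabla u_k$ converge in $L^2$. By the first paragraph, the limit of $u_k$ is $u$. Thus $\cL u_k\to\cL u$, and the formula for $E(u)$ follows. The tensors appearing in $S(u_k)$ converge as distributions and are bounded in $L^2$. So \eqref{eq:bochner} passes to the limit by lower semicontinuity.
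\end{proof}

The divergence identity in the next proof is of the kind used by Gidas and Spruck \cite{GS} for semilinear equations, and by Xu \cite{Xu} on the Heisenberg group. It contains no curvature or torsion.

\begin{proposition}\label{prop:kato}
Let $w>0$ be smooth with $w,\cL w\in L^2$, and put $q=|\nabla w|^2/w$. Then $q\in L^2$, and
\begin{equation}\label{eq:nonlinear}
 \int_M\cL w\,(\cL w+q)\ge|c|^2\lambda_*E(w)+\delta\int_Mq^2,
 \qquad\text{where}\quad \delta=\frac{4n-1}{2(n+1)(n+2)} .
\end{equation}
\end{proposition}

\begin{proof}
Where $\nabla w\ne0$, let $\xi_\alpha=\sqrt2\,w_\alpha/|\nabla w|$, so that $\xi_\alpha\overline{\xi_\alpha}=1$. With $B$ formed from $w$, put
\[
 \eta=\Re\Bigl(c\,\bigl(w_{\ba\bb}\,\xi_\alpha\xi_\beta+B_{\beta\ba}\,\xi_\alpha\overline{\xi_\beta}\bigr)\Bigr),
\]
and let $\eta=0$ where $\nabla w=0$. Set
\[
 m=\frac{n+1}{n},\qquad \gamma=\frac{2n^2+1}{2n(n+2)},\qquad\text{so that}\quad \frac{1-\gamma}{m}=\delta>0 .
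\]
The refined Kato inequality that we need is
\begin{equation}\label{eq:kato}
 \eta^2\le m\gamma\,S(w).
\end{equation}
For $n=1$ we have $B=0$, $|c|=2$ and $m\gamma=1$, so this is clear. For $n\ge2$, the eigenvalues of the trace-free Hermitian matrix $B$ have modulus at most $\sqrt{(n-1)/n}\,|B|$. Hence
\[
 \eta^2\le\Bigl(|w_{\alpha\beta}|+\sqrt{\tfrac{n-1}{n}}\,|B|\Bigr)^2
 \le\Bigl(1+\frac{(n-1)^2}{n(n+2)}\Bigr)\Bigl(|w_{\alpha\beta}|^2+\frac{n+2}{n-1}|B|^2\Bigr)=m\gamma\,S(w).
\]
In particular $\eta\in L^2$, by Lemma \ref{lem:core}.

Differentiating $q$ gives $wq_{\ba}=2w_{\beta\ba}w_{\bb}+2w_\beta w_{\bb\ba}-qw_{\ba}$. We substitute this into $\langle V_w,\nabla q\rangle=2\Re(c\,w_\alpha q_{\ba})$ and separate the trace of $w_{\beta\ba}$. Since $\Re c=1$, the result is
\begin{equation}\label{eq:divergence}
 \dv(qV_w)=m\,q\,\cL w+2q\eta-q^2 .
\end{equation}
Multiplying by $\chi_j^2$ and integrating, we obtain
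\[
 \int_M\chi_j^2q^2=\int_M\chi_j^2q\,(m\cL w+2\eta)+2\int_M\chi_jq\,\langle V_w,\nabla\chi_j\rangle .
\]
Thus $\|\chi_jq\|\le\|m\cL w+2\eta\|+\frac4j\|V_w\|$, and $q\in L^2$. Letting $j\to\infty$ gives $m\int_Mq\,\cL w=\int_M(q^2-2q\eta)$. We add this identity, divided by $m$, to \eqref{eq:bochner}, and use \eqref{eq:kato} to complete the square:
\[
 \int_M\cL w\,(\cL w+q)\ge|c|^2\lambda_*E(w)+\frac1m\int_M\Bigl(\frac{(\eta-\gamma q)^2}{\gamma}+(1-\gamma)q^2\Bigr).
\]
This implies \eqref{eq:nonlinear}.
\end{proof}

\subsection{Ground states and the mean distance}

For a self-adjoint operator, one would usually pass from an inequality of this type to a Sobolev inequality, and then to a diameter bound as in Bakry and Ledoux \cite{BL}. That route relies on the symmetry of the operator, which we lack when $n=1$. We use a linear eigenvalue problem instead. Inequality \eqref{eq:DV} below is an instance of the variational bound of Donsker and Varadhan \cite{DV}.

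Let $\mathcal H$ be the completion of $C_c^\infty(M)$ in the norm $\bigl(E(v)+\int_M(1+\rho)v^2\bigr)^{1/2}$. Since $\rho$ is proper, the inclusion $\mathcal H\subset L^2$ is compact. For $t>0$, define
\[
 r(t)=\inf\Bigl\{\frac{|c|^2}{t}E(v)+\int_M\rho v^2\ :\ v\in\mathcal H,\ \|v\|=1\Bigr\}.
\]
The function $r$ is nonincreasing. Test functions supported near $o$ show that $\lim_{t\to\infty}r(t)\le2\varepsilon$.

\begin{lemma}\label{lem:ground}
For each $t>0$ there is a function $w\in\mathcal H$ with $\|w\|=1$ such that
\begin{gather}
 E(w)+t\int_M\rho w^2\le t\,r(t),\label{eq:DV}\\
 |c|^2\lambda_*E(w)+\delta E(w)^2\le t\,|c|\,E(w)^{1/2}.\label{eq:energy}
\end{gather}
\end{lemma}

\begin{proof}
The form $\int_M\bigl(\langle V_u,\nabla v\rangle+(1+t\rho)uv\bigr)$ is bounded and coercive on $\mathcal H$. It therefore defines an inverse $G$ of $1-\cL+t\rho$, which is compact on $L^2$. Testing with the negative part of $Gh$ shows that $Gh\ge0$ when $h\ge0$. If moreover $h\in C_c^\infty$ is nonzero, then $Gh>0$ by Bony's principle, so $Gh$ dominates a positive multiple of $h$. Hence $G$ has positive spectral radius.

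The Krein-Rutman theorem \cite{KR} says that the spectral radius of a compact positivity preserving operator on $L^2$, if positive, is an eigenvalue with a nonnegative eigenfunction. We thus obtain $w\in\mathcal H$ and $\mu\in\mathbb R$ with
\begin{equation}\label{eq:ground}
 \cL w=(t\rho-\mu)w,\qquad w\ge0,\qquad \|w\|=1 .
\end{equation}
By the theorems of H\"ormander and Bony, $w$ is smooth and positive.

Multiply \eqref{eq:ground} by $\chi_j^2\rho w$. Since $|\nabla(\chi_j^2\rho)|\le9$, we get from \eqref{eq:V} that
\[
 \int_M\chi_j^2\rho\,(t\rho-\mu)w^2\le9|c|\,E(w)^{1/2}.
\]
As $\int_M\rho w^2<\infty$, it follows that $\rho w\in L^2$, and so $\cL w\in L^2$. Lemma \ref{lem:core} now gives $\mu=E(w)+t\int_M\rho w^2$.

Next let $v\in C_c^\infty$ with $\|v\|=1$. Multiplying \eqref{eq:ground} by $v^2/w$ gives
\[
 \mu-t\int_M\rho v^2=\int_M\Bigl(\frac{2v}{w}\langle V_w,\nabla v\rangle-\frac{v^2}{w^2}|\nabla w|^2\Bigr)\le|c|^2E(v).
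\]
By density, $\mu\le t\,r(t)$, which is \eqref{eq:DV}.

Finally, $w(\cL w+q)=\dv(wV_w)$, so
\[
 \int_M\cL w\,(\cL w+q)=\int_M(t\rho-\mu)\dv(wV_w)=-t\int_Mw\,\langle V_w,\nabla\rho\rangle\le t\,|c|\,E(w)^{1/2}.
\]
The integration by parts is justified by the cutoffs $\chi_j$, because $(t\rho-\mu)wV_w$ is integrable. We also have $E(w)=\int_Mqw\le\|q\|$. Proposition \ref{prop:kato} now gives \eqref{eq:energy}.
\end{proof}

We can now bound $r$ uniformly in $t$. Let $y(t)>0$ be the increasing function defined by
\[
 t=|c|\lambda_*\,y+\frac{\delta}{|c|}\,y^3 .
\]
Then \eqref{eq:energy} says that $E(w)\le y(t)^2$. By Fubini's theorem,
\begin{equation}\label{eq:integral}
 \int_0^\infty\frac{y(t)^2}{t^2}\,dt=\int_0^\infty\frac{2y\,dy}{|c|\lambda_*y+\delta y^3/|c|}=\frac{\pi}{\sqrt{\lambda_*\delta}} .
\end{equation}
Fix $b>1$, and use $w$ as a test function for $r(t/b)$. By \eqref{eq:DV},
\[
 r(t/b)\le\frac{|c|^2b}{t}E(w)+\int_M\rho w^2\le r(t)+(|c|^2b-1)\frac{y(t)^2}{t}.
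\]
Since $r$ is nonincreasing, for $0<t_0<t_1$ we have
\[
 \int_{t_0}^{t_1}\bigl(r(t/b)-r(t)\bigr)\frac{dt}{t}
 =\int_{t_0/b}^{t_0}r(t)\frac{dt}t-\int_{t_1/b}^{t_1}r(t)\frac{dt}t
 \ge\bigl(r(t_0)-r(t_1/b)\bigr)\log b .
\]
Letting $t_1\to\infty$ and using \eqref{eq:integral}, we conclude that
\begin{equation}\label{eq:r-bound}
 r(t_0)\le K+2\varepsilon\quad\text{for all }t_0>0,\qquad\text{where}\quad
 K=\frac{|c|^2b-1}{\log b}\cdot\frac{\pi}{\sqrt{\lambda_*\delta}} .
\end{equation}

Now let $t_0\to0$. By \eqref{eq:r-bound}, there are $v_k\in\mathcal H$ with $\|v_k\|=1$, $E(v_k)\to0$ and $\limsup\int_M\rho v_k^2\le K+2\varepsilon$. A subsequence converges in $L^2$ to a function $v$ with $\|v\|=1$ and $\nabla v=0$. Since $H$ is bracket generating, $v$ is constant. Hence $M$ has finite volume and $v^2=1/\Vol M$. By Fatou's lemma and \eqref{eq:rho},
\[
 \frac1{\Vol M}\int_Md(o,\cdot)\le(1+\varepsilon)(K+2\varepsilon),
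\]
and we may let $\varepsilon\to0$.

For $n\ge2$ we let $b\to1$, and $K$ tends to $\pi/\sqrt{\lambda_*\delta}=C_n/(2\sqrt\kappa)$. For $n=1$ we have $\lambda_*\delta=\kappa/8$, and the choice $b=5/2$ gives
\[
 K=\frac{9\sqrt8}{\log(5/2)}\cdot\frac{\pi}{\sqrt\kappa}<\frac{28\pi}{\sqrt\kappa}.
\]
Theorem \ref{thm:mean} is proved, and Theorem \ref{thm:myers} follows by the reduction in \S\ref{intro}.

\medskip

We close with the example showing that the coefficient $n+1$ in \eqref{eq:condition} is optimal. Under a change $\hat\theta=e^{2\varphi}\theta$, the components of the torsion and the Ricci tensor in a fixed $\theta$-unitary frame become \cite[\S2]{Lee}
\begin{align*}
 \hat A_{\alpha\beta}&=A_{\alpha\beta}+2i\varphi_{\alpha\beta}-4i\varphi_\alpha\varphi_\beta,\\
 \hat R_{\alpha\bb}&=R_{\alpha\bb}-(n+2)(\varphi_{\alpha\bb}+\varphi_{\bb\alpha})-\bigl(\Delta_b\varphi+2(n+1)|\nabla\varphi|^2\bigr)\delta_{\alpha\beta}.
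\end{align*}
Consider the flat Heisenberg group $\mathbb C^n\times\mathbb R$, with coordinates $(z,x)$ and unitary frame $Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_x$. Put $\zeta=x+i|z|^2$. The form $\hat\theta=\theta/|\zeta|$ descends to $S^{2n}\times S^1$, the quotient of the complement of the origin by $(z,x)\mapsto(2z,4x)$. The formulas above give
\[
 \hat R_{\alpha\bb}=(n+1)\frac{|z|^2}{|\zeta|^2}\,\delta_{\alpha\beta},\qquad
 \hat A_{\alpha\beta}=-i\,\frac{\bar z_\alpha\bar z_\beta}{\zeta^2}.
\]
Let $0\le C<n+1$. For $X\ne0$, the quantity $\hat R_{\alpha\bb}X^\alpha\overline{X^\beta}-C|\hat A_{\alpha\beta}X^\alpha X^\beta|$ is positive except on the two circles $\{z=0\}$, where it vanishes.

Along these circles, the invariant function $h=-|z|^2/|\zeta|$ satisfies $dh=0$ and $h_{\alpha\beta}=0$, and $h_{\alpha\bb}+h_{\bb\alpha}$ is negative definite. So for small $\varepsilon>0$, the form $e^{2\varepsilon h}\hat\theta$ satisfies \eqref{eq:condition} with $C$ in place of $n+1$, for some $\kappa>0$. Its finite cyclic covers satisfy the same inequality, while their diameters tend to infinity and their first eigenvalues tend to zero.

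\begin{thebibliography}{99}

\bibitem{ABR} A. Agrachev, D. Barilari, and L. Rizzi, \emph{Sub-Riemannian curvature in contact geometry}, J. Geom. Anal. \textbf{27} (2017), 366--408.

\bibitem{BL} D. Bakry and M. Ledoux, \emph{Sobolev inequalities and Myers's diameter theorem for an abstract Markov generator}, Duke Math. J. \textbf{85} (1996), 253--270.

\bibitem{BG} F. Baudoin and N. Garofalo, \emph{Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries}, J. Eur. Math. Soc. \textbf{19} (2017), 151--219.

\bibitem{BW} F. Baudoin and J. Wang, \emph{Curvature dimension inequalities and subelliptic heat kernel gradient bounds on contact manifolds}, Potential Anal. \textbf{40} (2014), 163--193.

\bibitem{Bony} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

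\bibitem{CCC} H.-D. Cao, S.-C. Chang, and C.-W. Chen, \emph{$C_0$-positivity and a classification of closed three-dimensional CR torsion solitons}, Math. Z. \textbf{296} (2020), 1065--1080.

\bibitem{ChangChiu} S.-C. Chang and H.-L. Chiu, \emph{Nonnegativity of CR Paneitz operator and its application to the CR Obata's theorem}, J. Geom. Anal. \textbf{19} (2009), 261--287.

\bibitem{CCY} S. Chanillo, H.-L. Chiu, and P. Yang, \emph{Embeddability for 3-dimensional Cauchy-Riemann manifolds and CR Yamabe invariants}, Duke Math. J. \textbf{161} (2012), 2909--2921.

\bibitem{Chiu} H.-L. Chiu, \emph{The sharp lower bound for the first positive eigenvalue of the sublaplacian on a pseudohermitian 3-manifold}, Ann. Global Anal. Geom. \textbf{30} (2006), 81--96.

\bibitem{DV} M. D. Donsker and S. R. S. Varadhan, \emph{On a variational formula for the principal eigenvalue for operators with maximum principle}, Proc. Nat. Acad. Sci. U.S.A. \textbf{72} (1975), 780--783.

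\bibitem{GN} N. Garofalo and D.-M. Nhieu, \emph{Lipschitz continuity, global smooth approximations and extension theorems for Sobolev functions in Carnot-Carath\'eodory spaces}, J. Anal. Math. \textbf{74} (1998), 67--97.

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem{GrahamLee} C. R. Graham and J. M. Lee, \emph{Smooth solutions of degenerate Laplacians on strictly pseudoconvex domains}, Duke Math. J. \textbf{57} (1988), 697--720.

\bibitem{Greenleaf} A. Greenleaf, \emph{The first eigenvalue of a sub-Laplacian on a pseudo-Hermitian manifold}, Comm. Partial Differential Equations \textbf{10} (1985), 191--217.

\bibitem{Hormander} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{Hughen} W. K. Hughen, \emph{The sub-Riemannian geometry of three-manifolds}, Ph.D. thesis, Duke University, 1995.

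\bibitem{IV} S. Ivanov and D. Vassilev, \emph{An Obata-type theorem on a three-dimensional CR manifold}, Glasg. Math. J. \textbf{56} (2014), 283--294.

\bibitem{IVsurvey} S. Ivanov and D. Vassilev, \emph{The Lichnerowicz and Obata first eigenvalue theorems and the Obata uniqueness result in the Yamabe problem on CR and quaternionic contact manifolds}, Nonlinear Anal. \textbf{126} (2015), 262--323.

\bibitem{KR} M. G. Krein and M. A. Rutman, \emph{Linear operators leaving invariant a cone in a Banach space}, Uspekhi Mat. Nauk \textbf{3} (1948), no. 1, 3--95.

\bibitem{Lee} J. M. Lee, \emph{Pseudo-Einstein structures on CR manifolds}, Amer. J. Math. \textbf{110} (1988), 157--178.

\bibitem{LiLuk} S.-Y. Li and H.-S. Luk, \emph{The sharp lower bound for the first positive eigenvalue of a sub-Laplacian on a pseudo-Hermitian manifold}, Proc. Amer. Math. Soc. \textbf{132} (2004), 789--798.

\bibitem{LiWang} S.-Y. Li and X. Wang, \emph{An Obata-type theorem in CR geometry}, J. Differential Geom. \textbf{95} (2013), 483--502.

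\bibitem{MorganTian} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monogr. 3, Amer. Math. Soc., 2007.

\bibitem{Rumin} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.

\bibitem{Takeuchi} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. \textbf{169} (2020), 3417--3438.

\bibitem{Tanno} S. Tanno, \emph{Sasakian manifolds with constant $\phi$-holomorphic sectional curvature}, T\^ohoku Math. J. \textbf{21} (1969), 501--507.

\bibitem{WYZ} Q. Wang, S.-T. Yau, and F. Zheng, \emph{On compact Hermitian surfaces with positive Strominger-Bismut sectional curvature}, arXiv:2609.14363.

\bibitem{Xu} L. Xu, \emph{Semi-linear Liouville theorems in the Heisenberg group via vector field methods}, J. Differential Equations \textbf{247} (2009), 2799--2820.

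\end{thebibliography}

\end{document}
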